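\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Right triangles of prescribed area]{An ergodic theorem along hyperbolas and an exponential bound for monochromatic right triangles of prescribed area}
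\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 05D10; Secondary 37A44, 11B30}

\begin{abstract}
Graham proved in 1980 that for every $r$ there is an integer $V$ such that each $r$-coloring of $\Z^2$ contains a monochromatic set $\{(x,y),(x+a,y),(x,y+b)\}$ with $ab=V$. He asked whether $V$ can be taken to be of reasonable size. We show that one can take $V\leq\exp(r^{O(1)})$, which is best possible apart from the exponent of $r$. A bound of the same form holds for sets of density $1/r$, for simplices in every dimension, and for arbitrary colorings of a real cube. The proof rests on a quantitative ergodic theorem for two commuting transformations, obtained by developing the idea of Bergelson and Moreira of averaging over dilations and translations together.
\end{abstract}
\maketitle

\section{Introduction}

A theorem of Graham \cite{Graham} says that, however the plane is colored with finitely many colors, some right triangle of area $1$ has all its vertices of one color. Graham deduced this from a statement about lattice points. Let $e_1,\dots,e_m$ be the standard basis of $\Z^m$, where $m\geq2$. By a \emph{corner} we mean a set
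$$\{z,\ z+a_1e_1,\ \dots,\ z+a_me_m\},\qquad z\in\Z^m,\quad a_1,\dots,a_m\in\N=\{1,2,\dots\},$$
and we call $a_1\cdots a_m$ its \emph{content}. Graham showed that for each $r$ there is an integer $V$ such that every $r$-coloring of $\Z^m$ has a monochromatic corner of content exactly $V$. Let $V_m(r)$ be the least such integer.

Congruence obstructions force $V_m(r)$ to grow at least exponentially in $r$. The upper bound that comes out of \cite{Graham} is an iterated van der Waerden number, with the number of iterations growing with $r$. This led Graham to the following problem (see \cite[p.~97]{Graham}, and \cite[Problem~1]{Kovac} for its version in a real cube).

\begin{question}\label{question}
Is there a reasonable upper bound for $V_m(r)$?
\end{question}

Earlier progress concerns relaxed versions of the question. Dumitrescu and Jiang \cite{DJ} obtained better estimates, still in terms of van der Waerden numbers, for triangles that need not be right-angled. Kova\v c \cite{Kovac} proved an exponential bound for \emph{measurable} colorings of a real cube whose dimension exceeds that of the simplex, and Bulj and Kova\v c \cite{BK} studied measurable planar sets. The two endpoints of the hypotenuse were considered by Bardestani and Mallahi-Karai \cite{BMK} for measurable colorings, and by Davies \cite{Davies}, who found an explicit bound for lattice colorings after adding a dimension.

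Our main partition result answers Question \ref{question}. Throughout the introduction, $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm_color}
For all $m,r\geq2$ we have
$$\lcm(1,\dots,r)^m\leq V_m(r)\leq\exp\big((mr)^C\big).$$
\end{theorem}

Since $\lcm(1,\dots,r)=e^{(1+o(1))r}$, only the value of the exponent $C$ is left undetermined. Rescaling the lattice gives a solution of \cite[Problem~1]{Kovac}, with no measurability assumption and no extra dimension.

\begin{corollary}\label{cor_real}
Let $n\geq m\geq2$ and $R\geq\exp((mr)^C)$. Every $r$-coloring of $[0,R]^n$ contains the vertices of a monochromatic $m$-dimensional right-angled simplex of volume $1$, whose perpendicular edges are parallel to coordinate axes.
\end{corollary}

Both statements come from a density theorem. We write $[N]=\{1,\dots,N\}$.

\begin{theorem}\label{thm_density}
For $m\geq2$ and $0<\delta\leq1$ there is a positive integer $V\leq\exp((m/\delta)^C)$ with the following property. If $N\geq4mV/\delta$, then every $E\subset[N]^m$ with $|E|\geq\delta N^m$ contains a corner of content $V$.
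\end{theorem}

The theorem in turn is a consequence of the following ergodic result. All measure preserving transformations in this paper are invertible and act on probability spaces.

\begin{theorem}\label{thm_ergodic}
For $0<\eta\leq1/2$ there are a positive integer $D\leq\exp(\eta^{-C})$ and a finite list $\Phi$ of pairs $(a,b)\in\N^2$, all satisfying $ab=D^2$, such that
$$\frac1{|\Phi|}\sum_{(a,b)\in\Phi}\mu\big(B\cap T^{-a}B\cap S^{-b}B\big)\geq\mu(B)^3-\eta$$
for any commuting measure preserving transformations $T,S$ of a space $(\Omega,\mu)$ and any measurable $B\subset\Omega$.
\end{theorem}

The term $\mu(B)^3$ cannot be increased, as Bernoulli actions of $\Z^2$ show. Forgetting the right-angled vertex, we obtain Davies's conjecture \cite{Davies} on the form $x^2-y^2$ with an exponential bound. The statement about $xy$ below was proved qualitatively by Fish \cite{Fish} for Cartesian products.

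\begin{corollary}\label{cor_forms}
For $0<\delta\leq1/2$ there is a positive integer $d\leq\exp(\delta^{-C})$ such that, whenever $E\subset\Z^2$ has upper density greater than $\delta$, each of the forms $xy$ and $x^2-y^2$ takes every value in $d^2\Z$ on $E-E$.
\end{corollary}

Our starting point is the work of Bergelson and Moreira \cite{BM} on $\{x+y,xy\}$ patterns in fields. They average over sets which are almost invariant under dilations as well as translations, observe that the projection onto translation invariant functions commutes with dilations, and dispose of the orthogonal complement by a van der Corput argument in the \emph{multiplicative} group. We follow this plan for the translations of $\Q^2$ and the dilations $(x,y)\mapsto(cx,y/c)$, which preserve content. Two further steps are needed. First, we are dealing with a triple correlation, so one application of van der Corput's trick does not lead to the mean ergodic theorem. We apply it three times, until all the remaining points lie on one horizontal line, and then use the dilations again. Second, a multiplicative F\o lner set has elements of size exponential in the number of dilations that it must respect. We keep this number polynomial by replacing long intervals with small random samples, in the manner of Alon and Roichman \cite{AR}.

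Related patterns in finite fields were treated by Bourgain and Chang \cite{BC} and by Han, Lacey and Yang \cite{HLY}, using estimates for complete exponential sums. Multiplicative averaging has been applied to sums and products in $\N$ by Richter \cite{Richter} and, quantitatively, by Green and Sawhney \cite{GS}. The only exponential sum estimate that we use is Weyl's inequality for squares.

Section \ref{sec_prelim} sets up the framework and derives the combinatorial statements from Theorem \ref{thm_ergodic}. In Section \ref{sec_main} we reduce that theorem to an estimate for functions which are nearly orthogonal to their translates. The estimate is proved in Section \ref{sec_estimate}, and Section \ref{sec_remarks} collects a few comments.

\section{Preliminaries}\label{sec_prelim}

The symbol $\E$ denotes the average over a finite list, counted with multiplicity. We put $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|_\T$ is the distance from $\theta$ to the nearest integer. The \emph{height} of a positive rational $p/q$ in lowest terms is $\hgt(p/q)=pq$. All implied constants are absolute.

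\subsection{Translations and hyperbolic dilations}

A \emph{rational system} is a probability space $(\Omega,\mu)$ with two commuting measure preserving actions $(T^x)_{x\in\Q}$ and $(S^y)_{y\in\Q}$ of the additive group $\Q$. We write $T=T^1$, $S=S^1$, $T^xf=f\circ T^x$ and $S^yf=f\circ S^y$. Functions on $\Omega$ are measurable and real valued, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mu)$.

The dilation $(x,y)\mapsto(cx,y/c)$ need not act on $\Omega$. We only ask that it approximately preserve the correlations of the functions at hand. (Processes whose correlations are exactly invariant under dilations are known as strongly stationary, see \cite{Jenvey}.)

\begin{definition}\label{def_hom}
Let $\Sigma\subset\Q_{>0}$ be finite and let $\eps>0$. A family of functions $\Omega\to[-1,1]$ is \emph{$(\Sigma,\eps)$-homogeneous} if
$$\left|\int\prod_{i=1}^kT^{cx_i}S^{y_i/c}g_i\,d\mu-\int\prod_{i=1}^kT^{x_i}S^{y_i}g_i\,d\mu\right|\leq\eps$$
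whenever $c\in\Sigma$, $k\leq4$, $x_i,y_i\in\Q$, and $g_1,\dots,g_k$ belong to the family (repetitions are allowed).
\end{definition}

The inequality then holds for $c\in\Sigma^{-1}$ as well. Hence the definition is symmetric in $T$ and $S$.

\subsection{Multiplicative F\o lner sets}

Averaging over a multiplicative F\o lner set makes any given set homogeneous. The next lemma also keeps track of the cost.

\begin{lemma}\label{lem_folner}
Let $\Sigma\subset\Q_{>0}$ be finite, let $J\in\N$, and put $D=\prod_{c\in\Sigma}\hgt(c)^J$. There is a finite list $\Phi$ of pairs $(a,b)\in\N^2$ with $ab=D^2$ which has the following property. Given commuting measure preserving transformations $T_0,S_0$ of $(\Omega_0,\mu_0)$ and a measurable set $B\subset\Omega_0$, there are a rational system and a function $f:\Omega\to\{0,1\}$ such that $\int f\,d\mu=\mu_0(B)$, the family $\{f\}$ is $(\Sigma,1/J)$-homogeneous, and
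$$\int f\cdot Tf\cdot Sf\,d\mu=\E_{(a,b)\in\Phi}\,\mu_0\big(B\cap T_0^{-a}B\cap S_0^{-b}B\big).$$
\end{lemma}

\begin{proof}
For $\mathbf j\in\{0,\dots,J-1\}^\Sigma$ let $u(\mathbf j)=\prod_{c\in\Sigma}c^{j_c}$, and let $\Phi$ be the list of the pairs $(Du(\mathbf j),D/u(\mathbf j))$. Their entries are positive integers.

We may assume that $T_0$ and $S_0$ are the time one maps of commuting actions of $\Q$. Indeed, we can replace $\Omega_0$ by $\Omega_0\times[0,1)^2$ and $B$ by $B\times[0,1)^2$, let $T_0^x$ send $(\omega,s,t)$ to $(T_0^{\lfloor s+x\rfloor}\omega,\{s+x\},t)$, and define $S_0^y$ similarly using the last coordinate.

Let $\Omega=\Omega_0\times\{0,\dots,J-1\}^\Sigma$, with the product of $\mu_0$ and the uniform measure, and set
$$T^x(\omega,\mathbf j)=\big(T_0^{xDu(\mathbf j)}\omega,\mathbf j\big),\qquad S^y(\omega,\mathbf j)=\big(S_0^{yD/u(\mathbf j)}\omega,\mathbf j\big),\qquad f(\omega,\mathbf j)=1_B(\omega).$$
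Every correlation of $f$ has the form $\E_{\mathbf j}\psi(u(\mathbf j))$ with $0\leq\psi\leq1$. Dilating by $c\in\Sigma$ turns it into $\E_{\mathbf j}\psi(cu(\mathbf j))$. This shifts the range of $j_c$ by one, so it changes the average by at most $1/J$. The other assertions are immediate.
\end{proof}

\subsection{Deriving the combinatorial results from Theorem \ref{thm_ergodic}}

\begin{proof}[Proof of Theorem \ref{thm_density}]
Let $K=\lceil4/\delta\rceil$ and $\delta_0=\delta/(4(K+m))$. Take $D$ from Theorem \ref{thm_ergodic} with $\eta=\delta_0^3/2$, and put $V=K!\,D^{2\lfloor m/2\rfloor}$. Then $\log V\leq(m/\delta)^{O(1)}$.

Identify $[N]^m$ with $(\Z/N\Z)^m$, give it the uniform probability measure, and let $T_i$ be the shift by $e_i$. For $i\neq j$ and $k\in\N$, let $E(i,j,k)$ be the set of $z\in E$ for which there are no $a,b\in\N$ with $ab=kD^2$ and $T_i^az,T_j^bz\in E$. This set has measure less than $\delta_0$. Otherwise Theorem \ref{thm_ergodic}, applied to it with the transformations $T_i^k$ and $T_j$, would contradict its definition.

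Remove from $E$ the following sets:
\begin{itemize}
\item $E(1,2,K!/a)$ for $a\in[K]$, and $E(2i-1,2i,1)$ for $2\leq i\leq m/2$;
\item the set of $z\in E$ such that $T_m^az\notin E$ for all $a\in[K]$;
\item the set of points having a coordinate greater than $N-V$.
\end{itemize}
The sets in the first item have total measure at most $(K+m)\delta_0=\delta/4$. The set in the second has $K$ disjoint translates, so its measure is at most $\delta/4$. The last set has measure at most $mV/N\leq\delta/4$. Hence some $z\in E$ remains.

If $m$ is odd, choose $a_m\in[K]$ with $T_m^{a_m}z\in E$ and put $k=K!/a_m$. If $m$ is even, put $k=K!$. We can now choose the remaining $a_i$ so that $T_i^{a_i}z\in E$ for every $i$, with $a_1a_2=kD^2$ and $a_{2i-1}a_{2i}=D^2$ for $2\leq i\leq m/2$. Then $a_1\cdots a_m=V$. In particular $a_i\leq V$, so $T_i^{a_i}z=z+a_ie_i$ in $\Z^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_color} and Corollary \ref{cor_real}]
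For the upper bound, apply Theorem \ref{thm_density} with $\delta=1/r$ and $N=4mrV$ to a largest color class in $[N]^m$. For the lower bound, fix $q\leq r$ and color each point by the sum of its coordinates modulo $q$. In a monochromatic corner every $a_i$ is divisible by $q$. Hence $q^m$ divides $V_m(r)$ for all $q\leq r$.

For the corollary we may restrict to a face and assume $n=m$. Let $\rho=(m!/V)^{1/m}\leq m$. If $R\geq mN$, the grid $\rho[N]^m$ lies in $[0,R]^m$, and a corner of content $V$ in $[N]^m$ is mapped to the vertex set of a simplex of volume $\rho^mV/m!=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_forms}]
Take $D$ from Theorem \ref{thm_ergodic} with $\eta=\delta^3/2$ and let $d=2D$. Fix $v,w\in\Z^2$. Choose a large square in which $E$ has density greater than $\delta$, view it as a discrete torus, and apply the theorem to the shifts by $v$ and $w$. For some $a,b$ with $ab=D^2$, a proportion at least $\delta^3/2$ of the points $z$ satisfy $z+av,z+bw\in E$ in the torus. If the square is large enough, this happens for some $z$ without wrapping around, and so $av-bw\in E-E$.

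Let $k\in\Z$. For $v=(4k,0)$ and $w=(0,-1)$, the form $xy$ takes the value $kd^2$ at $av-bw$. For $v=(k,k)$ and $w=(-1,1)$, so does the form $x^2-y^2$.
\end{proof}

\subsection{Some classical results}

The first is Weyl's inequality for squares, in the form given in \cite[Lemma~4.4]{GT}.

\begin{lemma}\label{lem_weyl}
There is an absolute constant $C_0\in\N$ such that the following holds. Let $N\geq3$, $\theta\in\T$, and let $I$ be a set of $X$ consecutive integers. If $|\E_{\ell\in I}\,e(\theta\ell^2)|\geq1/N$, then $\|q\theta\|_\T\leq N^{C_0}/X^2$ for some positive integer $q\leq N^{C_0}$.
\end{lemma}

The second is a standard sampling argument (compare \cite{AR}).

\begin{lemma}\label{lem_sample}
For integers $N,X\geq2$ there is a list $\cR$ of $O(N^2\log(NX))$ integers in $(X,2X]$ such that
$$\big|\E_{\ell\in\cR}\,e(\theta\ell^2)-\E_{X<\ell\leq2X}\,e(\theta\ell^2)\big|\leq1/N\qquad\text{for all }\theta\in\T.$$
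\end{lemma}

\begin{proof}
Choose $k$ integers from $(X,2X]$ independently and uniformly. By Hoeffding's inequality, for fixed $\theta$ the left hand side exceeds $1/(2N)$ with probability at most $4\exp(-k/(16N^2))$. It is a $16\pi X^2$-Lipschitz function of $\theta$, so it suffices to control it at $O(NX^2)$ equally spaced points. A union bound finishes the proof.
\end{proof}

Finally we need a well known consequence of H\"older's inequality (see \cite{Chu} for a version with conditional expectations).

\begin{lemma}\label{lem_holder}
Let $F:[H]^2\to[0,\infty)$, and put $F_1(k)=\E_nF(n,k)$ and $F_2(n)=\E_kF(n,k)$. Then $\E_{n,k}F(n,k)F_1(k)F_2(n)\geq(\E_{n,k}F(n,k))^3$.
\end{lemma}

\begin{proof}
On the support of $F$ write $F=(FF_1F_2)^{1/3}(F/F_1)^{1/3}(F/F_2)^{1/3}$. The functions $F/F_1$ and $F/F_2$, extended by zero, have mean at most $1$. Now apply H\"older's inequality.
\end{proof}

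\section{Proof of the ergodic theorem}\label{sec_main}

Given a rational system and $H\in\N$, define
$$P_T=\E_{n,n'\in[H]}T^{n-n'},\qquad P_S=\E_{n,n'\in[H]}S^{n-n'}.$$
These operators stand in for the projections onto invariant functions. We first show that, on a homogeneous function, they nearly commute with dilations. This is our counterpart of \cite[Lemma~3.1]{BM}. For a finite set $\Sigma\subset\Q_{>0}$ containing $1$, let
$$\Sigma_H=\big\{|n+cn'|:\ c\in\Sigma\cup\Sigma^{-1},\ n,n'\in\Z,\ |n|,|n'|\leq2H\big\}\setminus\{0\}.$$
Note that $\Sigma\subset\Sigma_H$.

\begin{lemma}\label{lem_commute}
Let $f:\Omega\to[0,1]$ and suppose that $\{f\}$ is $(\Sigma_H,1/H)$-homogeneous. Put $g_T=f-P_Tf$ and $g_S=f-P_Sf$. Then the family $\{f,P_Tf,P_Sf,g_T,g_S\}$ is $(\Sigma,O(H^{-1/2}))$-homogeneous, and
$$\langle Tg_T,g_T\rangle=O(1/H),\qquad\langle Sg_S,g_S\rangle=O(1/H).$$
\end{lemma}

\begin{proof}
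Let $\gamma=\langle Tf,f\rangle$. By homogeneity, $\langle T^tf,f\rangle=\gamma+O(1/H)$ whenever $|t|\in\Sigma_H$. For a finitely supported signed measure $\nu$ on $\Q$ write $T^\nu=\sum_t\nu(t)T^t$. Suppose that $\nu$ and $\nu'$ have total mass zero and total variation at most $2$, and that $|t-t'|\in\Sigma_H\cup\{0\}$ for all $t,t'$ in their respective supports. Expanding the inner product gives
\begin{equation}\label{eq_orth}
\langle T^\nu f,T^{\nu'}f\rangle=(\|f\|^2-\gamma)\sum_t\nu(t)\nu'(t)+O(1/H).
\end{equation}

Let $\kappa_c$ be the distribution of $c(n-n')$ for uniform $n,n'\in[H]$. Its atoms are at most $1/H$, and $P_T=T^{\kappa_1}$. For $c\in\Sigma\cup\Sigma^{-1}$, taking $\nu=\nu'=\kappa_c-\kappa_1$ in \eqref{eq_orth} yields
\begin{equation}\label{eq_commute}
\|T^{\kappa_c}f-P_Tf\|=O(H^{-1/2}).
\end{equation}
The same holds with $S$ in place of $T$.

A correlation of the functions $f,P_Tf,P_Sf$ is an average of correlations of $f$ alone. Dilate each of the latter by $c\in\Sigma$, at the cost of an error $1/H$. The result is the dilate of the original correlation, except that $P_Tf$ and $P_Sf$ are replaced by $T^{\kappa_c}f$ and $S^{\kappa_{1/c}}f$. By \eqref{eq_commute} we may replace them back with an error $O(H^{-1/2})$. The functions $g_T$ and $g_S$ take values in $[-1,1]$ and are handled by linearity. This proves the first assertion.

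For the second, use \eqref{eq_orth} with $\nu'=\delta_0-\kappa_1$, where $\delta_0$ is the point mass at $0$, and with $\nu$ the translate of $\nu'$ by $1$. Then $|\sum_t\nu(t)\nu'(t)|\leq3/H$. The argument for $S$ is the same.
\end{proof}

Most of the work lies in the next proposition, which plays the part of \cite[Lemma~3.2]{BM}.

\begin{proposition}\label{prop_key}
For every integer $N\geq3$ there are a number $\eps\geq N^{-O(1)}$ and a set $\Sigma\subset\Q_{>0}$ containing $1$, with at most $N^{O(1)}$ elements, each of height at most $\exp(N^{O(1)})$, such that the following holds in every rational system. If $\{f_0,f_1,f_2\}$ is $(\Sigma,\eps)$-homogeneous and $|\langle Tf_1,f_1\rangle|\leq\eps$, then
$$\int f_0\cdot Tf_1\cdot Sf_2\,d\mu=O(N^{-1/8}).$$
\end{proposition}

We postpone the proof to Section \ref{sec_estimate}.

\begin{proof}[Proof of Theorem \ref{thm_ergodic}]
Let $C_1$ be a large absolute constant and let $N=\lceil C_1\eta^{-8}\rceil$. Take $\Sigma$ and $\eps$ from Proposition \ref{prop_key}, and let $H=\lceil C_1\max(N,\eps^{-2})\rceil$. The set $\Sigma_H$ has $O(H^2|\Sigma|)$ elements, each of height at most $4H\max_{c\in\Sigma}\hgt(c)^2$. Apply Lemma \ref{lem_folner} to $\Sigma_H$ with $J=H$. This gives $D$ and $\Phi$, with $\log D\leq\eta^{-O(1)}$. It remains to show that the function $f$ provided by that lemma satisfies
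$$\int f\cdot Tf\cdot Sf\,d\mu\geq\Big(\int f\,d\mu\Big)^3-\eta.$$

In the notation of Lemma \ref{lem_commute}, the left hand side equals
$$\int f\cdot Tg_T\cdot Sf\,d\mu+\int f\cdot TP_Tf\cdot Sg_S\,d\mu+\int f\cdot TP_Tf\cdot SP_Sf\,d\mu.$$
By that lemma and the choice of $H$, Proposition \ref{prop_key} applies to the first integral. With the roles of $T$ and $S$ exchanged, it applies to the second. Both are therefore $O(N^{-1/8})$.

Since $|TP_Tf-P_Tf|\leq2/H$ pointwise, and likewise for $S$, the third integral is $\int f\cdot P_Tf\cdot P_Sf\,d\mu+O(1/H)$. Put $F^\omega(n,k)=f(T^nS^k\omega)$ for $n,k\in[H]$. Invariance of $\mu$, Lemma \ref{lem_holder} and Jensen's inequality give
\begin{align*}
\int f\cdot P_Tf\cdot P_Sf\,d\mu&=\int\E_{n,k}F^\omega(n,k)F^\omega_1(k)F^\omega_2(n)\,d\mu(\omega)\\
&\geq\int\big(\E_{n,k}F^\omega(n,k)\big)^3d\mu(\omega)\geq\Big(\int f\,d\mu\Big)^3.
\end{align*}
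The total error is $O(N^{-1/8})$, which is less than $\eta$ when $C_1$ is large enough.
\end{proof}

\section{Proof of Proposition \ref{prop_key}}\label{sec_estimate}

\subsection{The set of dilations}

With $C_0$ as in Lemma \ref{lem_weyl}, set
$$K=N^{C_0},\qquad L=K^2N^5,\qquad\eps=1/L,\qquad Q=(L^3)!,\qquad X_j=Q^{(N+2)j}\quad(j\in[N]).$$
Let $\cR_j\subset(X_j,2X_j]$ be the list given by Lemma \ref{lem_sample} for $N$ and $X_j$. As $\log X_j\leq N^{O(1)}$, we have $|\cR_j|\leq N^{O(1)}$. Let $\cC_j$ be the list of the numbers
$$\frac{\ell n}{Q^ju},\qquad(\ell,n,u)\in\cR_j\times[N]\times[L].$$

Call a pair $(\alpha,\beta)$ \emph{$j$-admissible} if $\alpha\in[L]$ and $\beta=Q^{j-i}\ell_0n_0$ for some $1\leq i<j$, $\ell_0\in\cR_i$ and $n_0\in[N]$. For such a pair,
\begin{equation}\label{eq_beta}
Q\mid\beta\qquad\text{and}\qquad\beta\leq2NQ^{N-1}X_{j-1}\leq X_j/Q^2.
\end{equation}
The reason for the definition is the following. If $i<j$ and $c\in\cC_i$, then there is a $j$-admissible pair $(\alpha,\beta)$ such that the ratios $c'/c$, for $c'\in\cC_j$, form the list
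\begin{equation}\label{eq_ratio}
\lambda n,\qquad\lambda=\frac{\alpha\ell}{\beta u},\qquad(\ell,n,u)\in\cR_j\times[N]\times[L].
\end{equation}
By \eqref{eq_beta}, these ratios all exceed $1$.

We let $\Sigma$ consist of the following numbers:
\begin{enumerate}
\item[(a)] $1$, and all members of $\cC_1,\dots,\cC_N$;
\item[(b)] $1/c-1/c'$, where $c\in\cC_i$, $c'\in\cC_j$ and $i<j$;
\item[(c)] $\alpha\beta\ell u$, where $(\alpha,\beta)$ is $j$-admissible, $\ell\in\cR_j$ and $u\in[L]$;
\item[(d)] $\beta^2p/p'$, where $\beta$ occurs in an admissible pair and $p,p'\in[L^2]$.
\end{enumerate}
There are $N^{O(1)}$ of them, and their heights are at most $X_N^{O(1)}\leq\exp(N^{O(1)})$.

From now on $f_0,f_1,f_2$ satisfy the hypotheses of the proposition, and we write $\Lambda=\int f_0\cdot Tf_1\cdot Sf_2\,d\mu$. Homogeneity gives
\begin{equation}\label{eq_small}
|\langle T^tf_1,f_1\rangle|\leq2\eps\qquad\text{whenever }|t|\in\Sigma.
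\end{equation}

\subsection{A multiplicative van der Corput argument}

For $c\in\Q_{>0}$ put $W_c=S^{-1/c}(f_0\cdot T^cf_1)$. Dilating by an element $c$ of type (a) gives $\Lambda=\langle W_c,f_2\rangle+O(\eps)$. We average over $j\in[N]$ and $c\in\cC_j$, and apply the Cauchy--Schwarz inequality:
\begin{equation}\label{eq_first}
\Lambda^2\leq\max_{i<j}\ \max_{c\in\cC_i}\big|\E_{c'\in\cC_j}\langle W_c,W_{c'}\rangle\big|+O(1/N).
\end{equation}
Let $k=1/c-1/c'$ and $z=c'/c$, so that $kc=1-1/z$ and $kc'=z-1$. Dilating by $k$, which is of type (b), we find
\begin{align*}
\langle W_c,W_{c'}\rangle&=\int f_0\cdot T^cf_1\cdot S^kf_0\cdot T^{c'}S^kf_1\,d\mu\\
&=\int f_0\cdot T^{1-1/z}f_1\cdot Sf_0\cdot T^{z-1}Sf_1\,d\mu+O(\eps)=\Gamma(z)+O(\eps),
\end{align*}
where
$$\Gamma(z)=\int G_0\cdot T^zG_1\cdot T^{-1/z}f_1\,d\mu,\qquad G_0=T^{-1}(f_0\cdot Sf_0),\quad G_1=T^{-2}Sf_1.$$
The functions $G_0$ and $G_1$ are bounded by $1$ and do not depend on $z$. By \eqref{eq_ratio} and \eqref{eq_first}, it is enough to prove that
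\begin{equation}\label{eq_goal}
\E_{\ell\in\cR_j}\E_{u\in[L]}\big|\E_{n\in[N]}\Gamma(\lambda n)\big|^4=O(1/N),\qquad\lambda=\frac{\alpha\ell}{\beta u},
\end{equation}
for every $j$ and every $j$-admissible pair $(\alpha,\beta)$. We fix these from now on.

\subsection{Two additive van der Corput arguments}

Write $F_s=f_1\cdot T^sf_1$. For $|h|<N$, let $I_h=\{n\in[N]:n+h\in[N]\}$, and for $n\in I_h$ put
$$s_n=\frac1n-\frac1{n+h}=\frac h{n(n+h)},$$
suppressing the dependence on $h$. Removing $G_0$ by the Cauchy--Schwarz inequality gives
\begin{align*}
\big|\E_{n}\Gamma(\lambda n)\big|^2&\leq\frac1{N^2}\sum_{|h|<N}\sum_{n\in I_h}\int T^{\lambda n}\big(G_1\cdot T^{\lambda h}G_1\big)\cdot T^{-1/(\lambda n)}F_{s_n/\lambda}\,d\mu\\
&\leq\frac1{N^2}\sum_{|h|<N}\Big\|\sum_{n\in I_h}T^{-\lambda n-1/(\lambda n)}F_{s_n/\lambda}\Big\|.
\end{align*}
We square, use the Cauchy--Schwarz inequality in $h$, and expand the norm. With $I_{h,d}=\{n\in I_h:n-d\in I_h\}$ and $b_n=1/n-1/(n-d)$, this yields
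$$\big|\E_{n}\Gamma(\lambda n)\big|^4\leq\frac2{N^3}\sum_{|h|,|d|<N}\ \sum_{n\in I_{h,d}}\big\langle F_{s_n/\lambda},\,T^{\lambda d+b_n/\lambda}F_{s_{n-d}/\lambda}\big\rangle.$$
Each inner product is a correlation of four translates of $f_1$ by $T$ alone. Dilate it by $\alpha\beta\ell u$, which is of type (c). This replaces $\lambda$ by $\alpha^2\ell^2$ and $1/\lambda$ by $\beta^2u^2$. Hence the left hand side of \eqref{eq_goal} is at most
\begin{equation}\label{eq_sum}
\frac2{N^3}\sum_{|h|,|d|<N}\ \sum_{n\in I_{h,d}}|\Psi_{h,d}(n)|+O(\eps),
\end{equation}
where
$$\Psi_{h,d}(n)=\E_{\ell\in\cR_j}\E_{u\in[L]}\big\langle F_{\beta^2u^2s_n},\,T^{\alpha^2d\ell^2+\beta^2u^2b_n}F_{\beta^2u^2s_{n-d}}\big\rangle.$$
The $O(N^2)$ terms with $hd=0$ contribute $O(1/N)$ to \eqref{eq_sum}. Thus \eqref{eq_goal}, and with it the proposition, follows from the next lemma.

\begin{lemma}\label{lem_pairs}
If $0<|h|,|d|<N$, then $\sum_{n\in I_{h,d}}|\Psi_{h,d}(n)|=O(1)$.
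\end{lemma}

\subsection{Proof of Lemma \ref{lem_pairs}}

The four points in $\Psi_{h,d}(n)$ form two pairs. The variable $\ell$ moves one pair relative to the other, while $u$ stretches both. We use $\ell$ to pass to local spectral measures of $f_1$, and then use $u$ to compare their frequencies.

Fix $h$ and $d$, and write $\Psi=\Psi_{h,d}$. Every element of $[N]$ divides $Q$, and $Q$ divides $\beta$. Therefore $\beta^2s_n$ and $\beta^2b_n$ are integer multiples of $Q$. Put
$$t_n=\beta^2s_n/Q\in\Z\quad(n\in I_h),\qquad M=\beta^2.$$

\medskip\noindent\emph{Step 1: averaging in $\ell$.} Let $U=\E_{\ell\in\cR_j}T^{\alpha^2d\ell^2}$. We claim that, in operator norm on $L^2(\mu)$,
\begin{equation}\label{eq_smooth}
\|UT^y-U\|=O(1/N)\qquad\text{for all }y\in Q\Z\text{ with }|y|\leq2QM.
\end{equation}
By the spectral theorem for $T$, it suffices to bound $|m(\zeta)|\,|e(y\zeta)-1|$ for $\zeta\in\T$, where $m(\zeta)=\E_{\ell\in\cR_j}e(\alpha^2d\ell^2\zeta)$. This is immediate if $|m(\zeta)|\leq2/N$. Otherwise Lemmas \ref{lem_sample} and \ref{lem_weyl} give $q\in[K]$ with $\|q\alpha^2d\zeta\|_\T\leq K/X_j^2$. Since $q\alpha^2|d|\leq KL^2N\leq L^3$, this integer divides $Q$ and hence $y$. By \eqref{eq_beta},
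$$\|y\zeta\|_\T\leq\frac{K|y|}{X_j^2}\leq\frac{2KQ\beta^2}{X_j^2}\leq\frac{2K}{Q^3}=O(1/N).$$
This proves \eqref{eq_smooth}.

We have $|\beta^2u^2b_n|\leq L^2M\leq QM$. So \eqref{eq_smooth} allows us to replace the shift $\beta^2u^2b_n$ in $\Psi(n)$ by $Q(w'-w)$, for any $w,w'\in[M]$. Averaging over $w$ and $w'$, we obtain
\begin{equation}\label{eq_local}
\Psi(n)=\E_{\ell,u}\Big\langle\E_{w\in[M]}T^{Qw}F_{Qu^2t_n},\ T^{\alpha^2d\ell^2}\,\E_{w'\in[M]}T^{Qw'}F_{Qu^2t_{n-d}}\Big\rangle+O(1/N).
\end{equation}

\medskip\noindent\emph{Step 2: local spectral measures.} For $\omega\in\Omega$ define a positive measure on $\T$ by
$$d\sigma_\omega(\xi)=\frac1M\Big|\sum_{w\in[M]}f_1(T^{Qw}\omega)e(w\xi)\Big|^2d\xi.$$
It is symmetric under $\xi\mapsto-\xi$ and has mass at most $1$. Expanding the square shows that, for $s\in\Z$,
\begin{align}
\int_\T e(s\xi)\,d\sigma_\omega(\xi)&=\E_{w\in[M]}T^{Qw}F_{Qs}(\omega)+O(|s|/M),\label{eq_coeff}\\
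\int_\Omega\int_\T e(s\xi)\,d\sigma_\omega(\xi)\,d\mu(\omega)&=\max(0,1-|s|/M)\,\langle T^{Qs}f_1,f_1\rangle.\label{eq_mean}
\end{align}
Since $|u^2t_n|/M\leq L^2/Q\leq1/N$ for all $n\in I_h$, we can insert \eqref{eq_coeff} into \eqref{eq_local}. Put $G(\theta)=\E_{u\in[L]}e(\theta u^2)$ and $\omega_\ell=T^{\alpha^2d\ell^2}\omega$. Then
\begin{equation}\label{eq_fourier}
\Psi(n)=\E_\ell\int_\Omega\int_\T\int_\T G(t_n\xi-t_{n-d}\xi')\,d\sigma_{\omega_\ell}(\xi')\,d\sigma_\omega(\xi)\,d\mu(\omega)+O(1/N).
\end{equation}
The measures appearing here do not depend on $n$.

\medskip\noindent\emph{Step 3: averaging in $u$.} Say that $n\in I_{h,d}$ is \emph{resonant} for $(\xi,\xi')$ if $|G(t_n\xi-t_{n-d}\xi')|\geq1/N$. By Lemma \ref{lem_weyl}, there is then $q\in[K]$ with
\begin{equation}\label{eq_resonant}
\|q(t_n\xi-t_{n-d}\xi')\|_\T\leq K/L^2.
\end{equation}
Write $\pi_n=n(n+h)$, which lies in $[N^2]$ for $n\in I_h$, and put $\rho_n=\pi_{n-d}/\pi_n$. The integer $t=\pi_nt_n=\beta^2h/Q$ is nonzero and independent of $n$, and $\pi_{n-d}t_n=t\rho_n$. Because $d\neq0$, the quantity $\rho_n$ is a ratio of two different monic quadratic polynomials in $n$. It therefore takes each value at most twice.

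Suppose that at least three integers are resonant for $(\xi,\xi')$. Two of them, $n_1$ and $n_2$, satisfy $\rho_{n_1}\neq\rho_{n_2}$. Let $q_1,q_2$ be the corresponding integers in \eqref{eq_resonant}. Multiply the relation for $n_1$ by $q_2\pi_{n_1-d}$, multiply the relation for $n_2$ by $q_1\pi_{n_2-d}$, and subtract. The terms in $\xi'$ cancel, and we are left with
$$\|v\xi\|_\T\leq\frac{2K^2N^2}{L^2}\leq\frac1{12L},\qquad\text{where }v=q_1q_2t(\rho_{n_1}-\rho_{n_2})\in\Z\setminus\{0\}.$$
Let $\mathcal V$ be the set of all nonzero integers of this form, with $q_1,q_2\in[K]$ and $n_1,n_2\in I_{h,d}$. Thus $|\mathcal V|\leq K^2N^2$. Put
$$\mathfrak M=\big\{\xi\in\T:\|v\xi\|_\T\leq1/(12L)\text{ for some }v\in\mathcal V\big\}.$$
We have shown that for $\xi\notin\mathfrak M$ and any $\xi'$ there are at most two resonant integers. Consequently, for all $\xi$ and $\xi'$,
$$\sum_{n\in I_{h,d}}|G(t_n\xi-t_{n-d}\xi')|\leq3+N\,1_{\mathfrak M}(\xi).$$
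Summing \eqref{eq_fourier} over $n$ gives
\begin{equation}\label{eq_major}
\sum_{n\in I_{h,d}}|\Psi(n)|\leq O(1)+N\int_\Omega\sigma_\omega(\mathfrak M)\,d\mu(\omega).
\end{equation}

\medskip\noindent\emph{Step 4: the exceptional frequencies.} If $\|v\xi\|_\T\leq1/(12L)$, then the real part of $e(kv\xi)$ exceeds $1/2$ for every $k\in[L]$. Hence
$$1_{\mathfrak M}(\xi)\leq4\sum_{v\in\mathcal V}\E_{k,k'\in[L]}\,e\big((k-k')v\xi\big).$$
For $k\neq k'$ we have
$$|Q(k-k')v|=\beta^2\cdot\frac{|k-k'|\,q_1q_2\,|h|\,|\pi_{n_1-d}\pi_{n_2}-\pi_{n_2-d}\pi_{n_1}|}{\pi_{n_1}\pi_{n_2}}.$$
The numerator is a positive integer not exceeding $LK^2N^5=L^2$, and the denominator is at most $N^4$. So this number is an element of $\Sigma$ of type (d). By \eqref{eq_mean} and \eqref{eq_small},
$$\int_\Omega\sigma_\omega(\mathfrak M)\,d\mu(\omega)\leq4|\mathcal V|\Big(\frac1L+2\eps\Big)\leq\frac{12K^2N^2}L=\frac{12}{N^3}.$$
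Together with \eqref{eq_major}, this proves Lemma \ref{lem_pairs} and completes the proof of Proposition \ref{prop_key}.\qed

\section{Some concluding remarks}\label{sec_remarks}

\subsection{}
The exponent $C$ is effective, but we have made no attempt to keep it small. We do not know whether $\log V_2(r)=O(r)$, which would match the congruence obstruction in Theorem \ref{thm_color}.

\subsection{}
Lemma \ref{lem_sample} is what makes the bound singly exponential. The variable $\ell$ has to be larger than the common denominator $Q$ of the fractions $1/n$, and $Q$ is exponential in $N$. The dilations of type (b) are differences of large rationals, over whose prime factors we have no control. If $\ell$ ran over the whole interval $(X_j,2X_j]$, there would be exponentially many such dilations, and Lemma \ref{lem_folner} would give a doubly exponential value of $D$.

\subsection{}
The fourth vertex $(x+a,y+b)$ cannot be added to the configuration in Theorem \ref{thm_color}. Kova\v c \cite{Kovac} has colored the plane with $25$ colors so that no rectangle of area $1$ is monochromatic. After scaling, this excludes monochromatic lattice rectangles of any one prescribed area.

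\end{document}
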